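\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pb}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\e}{\varepsilon}
\newcommand{\les}{\lesssim}

\begin{document}

\title{Symmetric groups are super-expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the symmetric and alternating groups have two-element generating sets whose Cayley graphs are expanders with respect to every Banach space of nontrivial type. In particular, they are super-expanders. This is the vector-valued form of a theorem of Kassabov. In place of character estimates we use a smoothing inequality for a central Markov operator, modeled on Xu's proof of the vector-valued Littlewood-Paley-Stein inequalities.
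\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group with a generating set $S$, let $X$ be a real Banach space and let $1<p<\infty$. The $X$-valued \emph{Poincar\'e inequality} on the Cayley graph of $(G,S)$ reads
\begin{equation}\label{poincare}
\frac1{|G|}\sum_{x,y\in G}\|f(x)-f(y)\|^p\le C^p\sum_{s\in S}\sum_{x\in G}\|f(xs)-f(x)\|^p,\quad\forall\, f:G\to X.
\end{equation}
A sequence $(G_i,S_i)$ with $|S_i|$ bounded and $|G_i|\to\infty$ is an \emph{expander with respect to $X$} if \eqref{poincare} holds for $p=2$ with $C$ independent of $i$. For $X=\mathbb R$ this is the usual notion. Following Mendel and Naor \cite{MN}, the sequence is a \emph{super-expander} if it is an expander with respect to every uniformly convex space. Recall also that $X$ has \emph{nontrivial type} if there are $r>1$ and $C$ such that
$$\Big(\E\big\|\sum_j\e_jx_j\big\|^2\Big)^{1/2}\le C\Big(\sum_j\|x_j\|^r\Big)^{1/r}$$
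for all finite sequences in $X$, the $\e_j$ being independent random signs. This class contains the uniformly convex spaces and some nonreflexive ones. It is stable under duality and under passing to $\ell_p(X)$ (see \cite{P1}).

Kassabov \cite{K} solved a long-standing problem by showing that $\Sym(N)$ and $\Alt(N)$ are expanders in the usual sense for suitable generating sets of bounded size. A different construction is due to Caprace and Kassabov \cite{CK}. Scalar expansion passes automatically to $L_p$-spaces and, more generally, to uniformly curved spaces \cite{P2}. For general uniformly convex spaces no such principle is available, and each family of graphs needs its own proof. The first examples were found by V. Lafforgue \cite{L1,L2}. We will use the following case of his result; see also \cite{dlS} for nonuniform lattices.

\begin{thm}[Lafforgue]\label{laf}
Let $\Sigma$ be a finite generating set of $\Gamma=\SL_3(\F_2[t])$ and let $X$ have nontrivial type. There is a constant $C$ such that \eqref{poincare} holds with $p=2$ whenever $G$ is a finite quotient of $\Gamma$ and $S$ is the image of $\Sigma$.
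\end{thm}

Further super-expanders come from the zigzag construction of \cite{MN}, from higher rank lattices (Liao \cite{Li}, Oppenheim \cite{O1}, de Laat and de la Salle \cite{LS}) and from Chevalley groups over commutative rings \cite{O2}. Yao \cite{Y} has recently extended strong property (T) of $\SL_3(\mathbb R)$ to all spaces of nontrivial type. None of these sources is known to yield alternating groups of large degree. The question of which finite simple groups can be made into super-expanders was raised for groups of Lie type by Mimura \cite{Mi}. To our knowledge it has remained open for the alternating and symmetric groups. Kassabov's proof does not apply, because it splits a representation into orthogonal irreducible parts and estimates their characters. We settle the problem affirmatively, with two generators and for the whole class of spaces in Theorem~\ref{laf}.

It is convenient to work with representations. By a \emph{representation in $X$} we mean an action by linear isometries on a closed subspace of $X$. Let $\gamma_X(G,S)$ be the least constant $\gamma$ such that
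\begin{equation}\label{gamma}
\max_{g\in G}\|g\xi-\xi\|\le\gamma\,\max_{s\in S}\|s\xi-\xi\|
\end{equation}
for every representation of $G$ in $X$ and every vector $\xi$ of it.

\begin{thm}\label{main}
Each of the groups $G=\Sym(N)$ and $G=\Alt(N)$, $N\ge3$, has a generating set $S_G$ of two elements such that the following holds for every Banach space $X$ of nontrivial type.
\begin{enumerate}[\rm(i)]
\item $\sup_G\gamma_X(G,S_G)<\infty$.
\item For every $1<p<\infty$, the pairs $(G,S_G)$ satisfy \eqref{poincare} with a constant depending only on $p$ and $X$.
\end{enumerate}
In particular, their Cayley graphs are super-expanders of degree at most $4$.
\end{thm}

\begin{rk}
The generators do not depend on $X$. Applying the theorem to $\ell_2$-sums of spaces shows that the constants depend on $X$ only through a type exponent and the corresponding type constant.
\end{rk}

\begin{rk}
Inequality \eqref{poincare} descends to the Schreier graph of any transitive action. Thus one pair of permutations gives super-expanders on the $k$-tuples of distinct points for all $k\le N$ at once, with a constant independent of $k$ and $N$.
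\end{rk}

Theorem~\ref{main} will be deduced by group theoretic arguments from the following special case.

\begin{thm}\label{special}
Let $N=2^{15u}$, where $u\ge6$ is even. There are generating sets $S_N$ of $\Sym(N)$, of size bounded by an absolute constant, such that $\sup_N\gamma_X(\Sym(N),S_N)<\infty$ for every $X$ of nontrivial type.
\end{thm}

The analytic idea comes from Xu's proof \cite{X} of the vector-valued Littlewood-Paley-Stein inequalities, which builds on work of Pisier \cite{P1} and of Hyt\"onen and Naor \cite{HN}. There a Markov operator is expressed through contractive projections, cotype gives an estimate of first order, and the semigroup law raises it to any order (see \cite[Lemmas 9--13]{X}). We apply this scheme to differences in space instead of derivatives in time. This is possible for central Markov operators, since they commute with all differences. Our projections also commute with each other, so random signs can replace martingales, and nontrivial type suffices. Heat smoothing on the discrete cube was used earlier for the base graph of \cite{MN}. From \cite{K} we take the plan of letting large groups act along parallel lines and of averaging over permutations of small support.

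Section~2 contains the smoothing estimates. Theorems~\ref{special} and \ref{main} are proved in Sections~3 and 4, and Section~5 lists some questions.

The notation $A\les B$ means $A\le CB$ with $C$ depending on $X$ only. In particular, $C$ is independent of $N$, of the representation and of the vector.

\section{A smoothing estimate}

From now on $X$ has nontrivial type. So does $X^*$; hence there are $2\le q<\infty$ and $\kappa\ge1$ such that, with $q'$ conjugate to $q$,
\begin{equation}\label{type}
\E\big\|\sum_j\e_jx_j^*\big\|\le\kappa\Big(\sum_j\|x^*_j\|^{q'}\Big)^{1/q'},\quad\forall\,x_j^*\in X^*.
\end{equation}
Consider a representation of a finite group $G$ in $X$. We identify a probability measure on $G$ with the corresponding element of the group algebra and with the contraction that it induces. The uniform measure on a subgroup $H$ is denoted by $P_H$. If $g^2=1$, then
$$P_g=\frac{1+g}2\quad\text{and}\quad D_g=\frac{1-g}2$$
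are contractive projections. Given a vector $\xi$, put $\delta(g)=\|g\xi-\xi\|$ and $\delta(A)=\max_{g\in A}\delta(g)$ for $A\subset G$. We will use the following facts freely:
\begin{enumerate}[$\bullet$]
\item $\delta(gh)\le\delta(g)+\delta(h)$ and $\delta(g^{-1})=\delta(g)$;
\item $\|\mu\xi-\xi\|\le\delta(A)$ if $\mu$ is a probability measure on $A$;
\item $\delta(H)\le2\|\xi-w\|$ if $w$ is fixed by $H$.
\end{enumerate}

\begin{lem}\label{exch}
Let $(g_0,\dots,g_m)$ be an exchangeable random sequence of pairwise commuting elements of $G$ with $g_j^2=1$. Then for every vector $v$
$$\E\big\|D_{g_0}P_{g_1}\cdots P_{g_m}v\big\|^q\le\frac{\kappa^q}{m+1}\,\|v\|^q.$$
\end{lem}

\begin{proof}
Fix the $g_j$ and let $F(\e)=\prod_j(P_{g_j}+\e_jD_{g_j})v$ for $\e\in\{-1,1\}^{m+1}$. The $j$-th factor is $1$ or $g_j$, so $\|F(\e)\|=\|v\|$. Put
$$v_j=\E_\e\,\e_jF(\e)=D_{g_j}\prod_{i\ne j}P_{g_i}v.$$
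For $x_j^*\in X^*$, inequality \eqref{type} gives
$$\sum_j\langle x_j^*,v_j\rangle=\E_\e\Big\langle\sum_j\e_jx_j^*,F(\e)\Big\rangle\le\kappa\|v\|\Big(\sum_j\|x_j^*\|^{q'}\Big)^{1/q'}.$$
Hence $\sum_j\|v_j\|^q\le\kappa^q\|v\|^q$. By exchangeability the $m+1$ terms have the same expectation.
\end{proof}

The next lemma is the smoothing estimate for the symmetric group.

\begin{lem}\label{smooth}
Let $G=\Sym(N)$, $m\ge1$ and $2m+2\le N$. Put $T=\E\,P_{\sigma_1}\cdots P_{\sigma_m}$, where $(\sigma_1,\dots,\sigma_m)$ is a uniformly random sequence of disjoint transpositions. If $\tau_1,\dots,\tau_k$ are independent uniformly random transpositions, then for every vector $v$
$$\E\big\|D_{\tau_1}\cdots D_{\tau_k}T^kv\big\|^q\le\Big(\frac{\kappa^q}m+\frac{4m}N\Big)^k\|v\|^q.$$
\end{lem}

\begin{proof}
Take $\tau_1$ independent of the $\sigma_i$. By Jensen's inequality,
$$\E\|D_{\tau_1}Tv\|^q\le\E\|D_{\tau_1}P_{\sigma_1}\cdots P_{\sigma_m}v\|^q.$$
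The event that $\tau_1$ meets some $\sigma_i$ has probability at most $4m/N$, and on it we bound the integrand by $\|v\|^q$. Conditionally on its complement, $(\tau_1,\sigma_1,\dots,\sigma_m)$ is a uniformly random sequence of disjoint transpositions, so Lemma~\ref{exch} applies. This proves the case $k=1$. The measure $T$ is invariant under conjugation, whence
$$D_{\tau_1}\cdots D_{\tau_k}T^k=(D_{\tau_1}T)\cdots(D_{\tau_k}T).$$
The general case follows by integrating in $\tau_1,\dots,\tau_k$ successively.
\end{proof}

\begin{rk}
The link with \cite{X} is most direct when $X$ satisfies the convexity inequality used there, $\|\frac{x+y}2\|^q+c\|\frac{x-y}2\|^q\le\frac12(\|x\|^q+\|y\|^q)$. Let $T_0=\E P_\tau$, take $x=T_0^iv$ and $y=\tau x$, and sum over $i$. This gives
$$c\sum_{i\ge0}\E\|D_\tau T_0^iv\|^q\le\|v\|^q,$$
a spatial analogue of the case $p=q$ of \cite[Theorem~6\,(i)]{X}. Its terms decrease, so for such spaces one could use $T_0^m$ in place of $T$.
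\end{rk}

Our second application of Lemma~\ref{exch} passes from simple tensors to their span. It combines smoothing with the self-correction trick of \cite{BLR}.

\begin{lem}\label{bilinear}
Let $A$ and $B$ be finite vector spaces over $\F_2$, let $H\subset G$ be an abelian subgroup, and let $\beta:A\times B\to H$ be a homomorphism in each variable whose values generate $H$. Then
$$\delta(H)\les\delta\big(\beta(A\times B)\big).$$
\end{lem}

\begin{proof}
Let $g=\beta(a,b)$, where $a$ and $b$ are independent and uniform. Then $g^2=1$. Put $T=\E P_g$ and $m=\lceil(8\kappa)^q\rceil$. Lemma~\ref{exch}, applied to independent copies of $g$, gives
$$\E\|D_gT^mv\|\le\tfrac18\|v\|\quad\text{for every }v.$$
Any fixed value $h=\beta(a_0,b_0)$ is a product of four elements distributed like $g$:
$$h=\beta(a,b)\,\beta(a+a_0,b)\,\beta(a,b+b_0)\,\beta(a+a_0,b+b_0).$$
Since $\|D_hw\|=\frac12\|hw-w\|$ is subadditive in $h$, we obtain the operator bound $\|D_hT^m\|\le\frac12$. As $D_h$ is a projection commuting with $T$, we have $D_hT^{jm}=(D_hT^m)^jD_h$. Thus, with $M=\delta(\beta(A\times B))$,
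$$\|D_hT^i\xi\|\le2^{-\lfloor i/m\rfloor}\,\frac M2,\quad i\ge0.$$
Now $1-T=\E D_g$, so $\sum_{i\ge0}\|T^i\xi-T^{i+1}\xi\|\le mM$. Therefore $T^i\xi$ converges to a vector within distance $mM$ of $\xi$. The limit is annihilated by every $D_h$, hence is fixed by $H$. So $\delta(H)\le2mM$.
\end{proof}

\section{Proof of Theorem~\ref{special}}

Let $n=15u$, $\Omega=\F_2^n$ and $G=\Sym(\Omega)$, so that $|\Omega|=N$. To a subspace $V\subset\Omega$ we attach two subgroups of $G$. The group $\cG(V)$ consists of all permutations which preserve each coset of $V$. Its abelian subgroup $\cH(V)$ consists of the maps
$$x\mapsto x+F(x+V),\qquad F:\Omega/V\to V\ \text{ an arbitrary function}.$$
We will first bound $\delta$ on the groups $\cH(V)$. Lemma~\ref{smooth} will then transfer the bound to $\cG(V)$ when $\dim V$ is a small multiple of $n$, and $G$ is a product of boundedly many such groups.

We begin with the generators. Write
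$$\Omega=Q\times Z,\qquad Q=\F_2^3,\qquad Z=Z_1\times\cdots\times Z_5,$$
where each $Z_i$ is a vector space of dimension at most $3u$. Fix a nonzero vector $e\in Q\subset\Omega$. We define six subgroups $G_0,\dots,G_5$ of $G$, all of them quotients of $\Gamma=\SL_3(\F_2[t])$.

The group $G_0$ is $\SL_3(\F_{2^{5u}})$, acting through a linear identification of $\Omega$ with $\F_{2^{5u}}^3$. It is transitive on the nonzero vectors.

Let $\K=\F_{2^{4u}}$ and $W=\F_2^{3u}$. For $1\le i\le5$, choose an $\F_2$-linear identification of $\Omega$ with $\K^3\times W$ in which $e=((1,0,0),0)$ and the $Z_i$-coordinate is a function of the $W$-coordinate. This is possible because the kernel of the $Z_i$-coordinate contains $e$ and has dimension at least $12u$. Let $G_i$ be $\SL_3(\K)^W$, with the factor of index $w$ acting on $\K^3\times\{w\}$. There are at least $2^{4u}/(8u)\ge|W|$ irreducible polynomials of degree $4u$ over $\F_2$, so the ring $\K^W$ is a quotient of $\F_2[t]$. As $G_i=\SL_3(\K^W)$ is generated by elementary matrices, it is a quotient of $\Gamma$.

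Finally, enumerate $\Omega$ as $y_1,\dots,y_N$ so that $y_{2j}=y_{2j-1}+e$ and each coset of $Q$ consists of eight consecutive terms. The set $S=S_N$ consists of:
\begin{enumerate}[$\bullet$]
\item the images in $G_0,\dots,G_5$ of a fixed finite generating set $\Sigma$ of $\Gamma$;
\item the elements of $\Alt(Q)$, acting on the first factor of $Q\times Z$;
\item the cycle $c=(y_1\,y_2\cdots y_N)$ and the transposition $(y_1\,y_2)$;
\item one product $\iota$ of $m_0=N^{1/5}$ disjoint transpositions.
\end{enumerate}
This set has bounded size, and it generates $G$ because of the third item.

In the rest of the section we fix a representation of $G$ in $X$ and a vector $\xi$ with $\delta(S)\le1$. We must show that $\delta(G)\les1$. Theorem~\ref{laf}, applied to $f(g)=g\xi$, bounds the average of $\delta$ over $G_i$. Averaging the inequality $\delta(g)\le\delta(h)+\delta(h^{-1}g)$ over $h\in G_i$, we get
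\begin{equation}\label{Gi}
\delta(G_i)\les1,\quad 0\le i\le5.
\end{equation}

\begin{lem}\label{shear}
We have $\delta(\cH(V))\les1$ for every subspace $V\subset\Omega$.
\end{lem}

\begin{proof}
For $\lambda\in\Alt(Q)$ and $f:Z\to\F_2$, let $\lambda^f$ act as $\lambda$ on $Q\times\{z\}$ if $f(z)=1$, and trivially there otherwise. Let $\theta\in\Alt(Q)$ be the translation by $e$. Every nontrivial translation of $\Omega$ is conjugate to $\theta$ by an element of $G_0$, so $\delta\les1$ on translations.

Suppose that $f$ depends only on the $Z_i$-coordinate, and use the $i$-th identification of $\Omega$ with $\K^3\times W$. The map
$$(x_1,x_2,x_3,w)\mapsto(x_1+f(w)x_2,x_2,x_3,w)$$
belongs to $G_i$. Its commutator with the translation by $((0,1,0),0)$ is $\theta^f$. Thus \eqref{Gi} gives $\delta(\theta^f)\les1$ for such $f$.

Next we multiply functions by means of commutators, as in Barrington's theorem \cite{Ba}. The group $\Alt(Q)$ is simple and of fixed order, so each of its elements $\lambda$ is a product of boundedly many conjugates of $\theta$. Since $\Alt(Q)\subset S$, it follows that
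\begin{equation}\label{lambda}
\delta(\lambda^f)\les1+\delta(\theta^f)\quad\text{for all }f:Z\to\F_2.
\end{equation}
We can write $\theta=[\lambda_1,\lambda_2]$, where $\lambda_1$ is a transvection and $\lambda_2$ a translation of $Q$; both are even. Then $\theta^{ff'}=[\lambda_1^f,\lambda_2^{f'}]$, so
$$\delta(\theta^{ff'})\les1+\delta(\theta^f)+\delta(\theta^{f'}).$$
For $i=2,\dots,5$ in turn, apply Lemma~\ref{bilinear} to $\beta(f,f')=\theta^{ff'}$, where $f$ is a function on $Z_1\times\cdots\times Z_{i-1}$ and $f'$ is a function on $Z_i$. The products $ff'$ span all functions on $Z_1\times\cdots\times Z_i$. After these four steps we have $\delta(\theta^f)\les1$ for every $f$. An element of $\Alt(Q)^Z$ is a product of at most $|\Alt(Q)|$ elements $\lambda^f$, so \eqref{lambda} yields $\delta(\Alt(Q)^Z)\les1$.

The group $\cH(\F_2e)$ is generated by the commuting transpositions $\tau_j=(y_{2j-1}\,y_{2j})$. Let $H$ be the subgroup generated by the products $\tau_{2j-1}\tau_{2j}$. Then $H\subset\Alt(Q)^Z$, and $c^2Hc^{-2}$ contains the products $\tau_{2j}\tau_{2j+1}$. Hence
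$$\cH(\F_2e)=H\cdot c^2Hc^{-2}\cdot\{1,\tau_1\}.$$
Conjugating by $G_0$, we obtain $\delta(\cH(\F_2v))\les1$ for every $v\in\Omega$.

For a general $V$, let $\beta(f,v)$ be the map $x\mapsto x+f(x+V)v$, where $f:\Omega/V\to\F_2$ and $v\in V$. It lies in $\cH(\F_2v)$, and these maps generate $\cH(V)$. One more application of Lemma~\ref{bilinear} finishes the proof.
\end{proof}

\begin{lem}\label{support}
If $g\in G$ moves at most $m_0=N^{1/5}$ points, then $\delta(g)\les1$.
\end{lem}

\begin{proof}
Let $(a_i)$ and $(b_i)$ be two sequences, each of $2m_0$ distinct points. Choose a uniformly random decomposition $\Omega=U\oplus U'$ with $\dim U=\dim U'=n/2$. A given nonzero vector lies in $U$ with probability at most $N^{-1/2}$, and likewise for $U'$. Since $4m_0^2N^{-1/2}<1$, there is a decomposition in which the $a_i$ have distinct $U'$-coordinates and the $b_i$ have distinct $U$-coordinates. An element of $\cH(U)$ then changes the $U$-coordinate of each $a_i$ into that of $b_i$, and an element of $\cH(U')$ corrects the remaining coordinates.

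Thus any such sequence can be mapped to any other by an element with $\delta\les1$. Consequently $\delta\les1$ on the conjugates of $\iota$ and on the transpositions. Let $\sigma$ be a product of $2j\le m_0$ disjoint transpositions. Split it into two halves $\sigma_1,\sigma_2$, and let $\rho$ be a product of $m_0-j$ further disjoint transpositions. Then $\sigma=(\sigma_1\rho)(\sigma_2\rho)$ is a product of two conjugates of $\iota$. An odd involution requires one more transposition. Finally, $g$ is a product of two elements of order at most two whose supports lie in that of $g$.
\end{proof}

Let $V$ be a subspace of even dimension $2h$, and fix a decomposition $V=U\oplus U'$ with $\dim U=\dim U'=h$. For an integer $r\ge1$, to be chosen later, define the probability measure
$$\nu^V=\big(P_{\cH(U')}P_{\cH(U)}P_{\cH(U')}\big)^r$$
on $\cG(V)$. It is invariant under inversion. A uniform element of $\cH(U)$ or $\cH(U')$ has independent restrictions to the cosets of $V$. Therefore
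$$\nu^V=\prod_{E\in\Omega/V}\nu_E,$$
where $\nu_E$ is a probability measure on $\Sym(E)$, also invariant under inversion. The following is a form of the argument of Luby and Rackoff \cite{LR}.

\begin{lem}[Luby-Rackoff]\label{feistel}
Under $\nu_E$, the image of any sequence of $j$ distinct points of $E$ is within total variation distance $(j^22^{-h})^r$ of the uniform law on such sequences.
\end{lem}

\begin{proof}
We may assume $j^22^{-h}<1$. Put $\alpha=\binom j22^{-h}$, identify $E$ with $U\times U'$, and first let $r=1$. After the first of the three steps, the $U'$-coordinates of the points are distinct with probability at least $1-\alpha$. Indeed, two points with the same $U$-coordinate keep different $U'$-coordinates, and any other two collide with probability $2^{-h}$. On this event the second step makes the $U$-coordinates independent and uniform. If these are distinct, the third step does the same for the $U'$-coordinates. Hence each sequence with distinct $U$-coordinates is reached with probability at least $(1-\alpha)|E|^{-j}$.

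So all transition laws of this Markov chain dominate one fixed measure of mass at least $(1-\alpha)^2\ge1-j^22^{-h}$. The chain therefore contracts total variation distances by the factor $j^22^{-h}$. As the uniform law is stationary, the assertion follows for every $r$.
\end{proof}

On vectors whose differences of order $k$ are small, almost $2k$-wise independence is as good as uniformity. To state this, put
$$\Delta_E(v)=\max\|D_{\tau_1}\cdots D_{\tau_k}v\|,$$
the maximum being over all sequences of $k$ disjoint transpositions in $\Sym(E)$.

\begin{lem}\label{local}
Suppose that $R=|E|\ge2k$ and $(4k^22^{-h})^r\le\e$. Then for every vector $v$
$$\big\|(\nu_E-P_{\Sym(E)})v\big\|\le(2R)^k\big(\Delta_E(v)+\e\|v\|\big).$$
\end{lem}

\begin{proof}
Let $z=(\nu_E-P_{\Sym(E)})v$. For $0\le j\le k$, let $a_j$ be the maximum of $\|D_{\tau_1}\cdots D_{\tau_j}z\|$ over disjoint transpositions $\tau_1,\dots,\tau_j$ in $\Sym(E)$. We have to bound $a_0$.

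Fix $j<k$ and such transpositions. Let $A$ be the union of their supports, $H=\Sym(E\setminus A)$ and $w=D_{\tau_1}\cdots D_{\tau_j}z$. Every element of $H$ is a product of at most $R$ transpositions of $H$, so
$$\|w-P_Hw\|\le2R\,a_{j+1}.$$
The measures $P_H\nu_E$ and $P_{\Sym(E)}$ are uniform on each coset $Hg$, and that coset is determined by the restriction of $g^{-1}$ to $A$. By Lemma~\ref{feistel} and the symmetry of $\nu_E$, their total variation distance is at most $\e$. Thus $\|P_Hz\|\le2\e\|v\|$. Since $P_H$ commutes with $D_{\tau_1},\dots,D_{\tau_j}$, the same bound holds for $P_Hw$. We conclude that
$$a_j\le2R\,a_{j+1}+2\e\|v\|.$$

For $j=k$, note that $D_{\tau_k}P_{\Sym(E)}=0$. Also $D_{\tau_1}\cdots D_{\tau_k}g=gD_{\tau_1'}\cdots D_{\tau_k'}$ for $g\in\Sym(E)$, where the $\tau_i'=g^{-1}\tau_ig$ are again disjoint. Hence $a_k\le\Delta_E(v)$. Iterating the recursion and using $2\sum_{j<k}(2R)^j\le(2R)^k$, we obtain the lemma.
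\end{proof}

\begin{proof}[Proof of Theorem~\ref{special}]
Subtracting $P_G\xi$ from $\xi$ does not change $\delta$. So we may assume that $P_G\xi=0$, and then
\begin{equation}\label{norm}
\|\xi\|\le\delta(G).
\end{equation}
Since $\delta(G)\le N!$, we may also assume that $N$ is larger than a constant depending on $X$. Put
$$k=\lceil28q\rceil,\quad r=20k,\quad h=\Big\lfloor\frac n{100q}\Big\rfloor,\quad R=4^h,\quad m=\lfloor N^{1/6}\rfloor,\quad\e=N^{-k/(7q)}.$$
For large $N$ we have $R\ge2k$ and
$$2km\le N^{1/5},\quad\frac{\kappa^q}m+\frac{4m}N\le N^{-1/7},\quad4k^22^{-h}\le N^{-1/(140q)},\quad2R^3\le N^{1/(14q)}.$$
The last two inequalities give
\begin{equation}\label{parameters}
(4k^22^{-h})^r\le\e\quad\text{and}\quad N(2R^3)^k\e\le N^{1-k/(14q)}\le\frac1N.
\end{equation}

Let $T$ be as in Lemma~\ref{smooth} and put $\eta=T^k\xi$. The measure $T^k$ is carried by permutations moving at most $2km$ points, so Lemma~\ref{support} gives
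\begin{equation}\label{eta}
\|\eta-\xi\|\les1.
\end{equation}
By Lemma~\ref{smooth}, $\E\|D_{\tau_1}\cdots D_{\tau_k}\eta\|\le\e\|\xi\|$ for independent uniform transpositions. For large $N$ these are disjoint with probability at least $\frac12$. Hence the expectation is at most $2\e\|\xi\|$ for a uniformly random sequence of disjoint transpositions.

Now fix a subspace $V$ of dimension $2h$, and let $g$ be a random permutation with law $\nu^\Omega$. For fixed disjoint transpositions $\tau_1,\dots,\tau_k$,
$$\|D_{\tau_1}\cdots D_{\tau_k}g^{-1}\eta\|=\|D_{g\tau_1g^{-1}}\cdots D_{g\tau_kg^{-1}}\eta\|\le\|\xi\|.$$
By Lemma~\ref{feistel} for the whole space $\Omega$, the sequence $(g\tau_ig^{-1})$ is within total variation distance $\e$ of a uniformly random sequence of disjoint transpositions. So the expectation of this norm is at most $3\e\|\xi\|$. Bounding a maximum by a sum, we get
$$\E\,\Delta_E(g^{-1}\eta)\le3R^{2k}\e\|\xi\|\quad\text{for every }E\in\Omega/V.$$
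We have $P_{\cG(V)}=\prod_EP_{\Sym(E)}$, and the contractions attached to different cosets commute. A telescoping sum, Lemma~\ref{local} and \eqref{parameters} therefore yield
\begin{align*}
\E\big\|(\nu^V-P_{\cG(V)})g^{-1}\eta\big\|
&\le\sum_{E\in\Omega/V}\E\big\|(\nu_E-P_{\Sym(E)})g^{-1}\eta\big\|\\
&\le4N(2R^3)^k\e\|\xi\|\le\frac4N\|\xi\|.
\end{align*}
Choose $g$ in the support of $\nu^\Omega$ for which the norm on the left is at most $4\|\xi\|/N$. By Lemma~\ref{shear}, $\delta\les r\les1$ on the supports of $\nu^\Omega$ and $\nu^V$. Together with \eqref{eta}, this gives $\|\nu^Vg^{-1}\eta-\xi\|\les1$. The vector $P_{\cG(V)}g^{-1}\eta$ is fixed by $\cG(V)$, so
\begin{equation}\label{GV}
\delta(\cG(V))\les1+\frac{\|\xi\|}N\quad\text{whenever }\dim V=2h.
\end{equation}

By K\H{o}nig's edge coloring theorem, every permutation of a rectangular array is a product of three permutations which preserve each row, each column and each row, respectively (see \cite{Be}). Applied in every coset, this shows that
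$$\cG(V'+V'')=\cG(V')\,\cG(V'')\,\cG(V').$$
(If the sum is not direct, first shrink $V''$.) Write $\Omega=V_1+\cdots+V_J$ with $\dim V_i=2h$ and $J=\lceil n/(2h)\rceil\les1$. By induction,
$$G=\cG(V_1)\cdots\cG(V_{J-1})\,\cG(V_J)\,\cG(V_{J-1})\cdots\cG(V_1).$$
Thus \eqref{GV} and \eqref{norm} give $\delta(G)\le C(1+\delta(G)/N)$, with $C$ depending only on $X$. For $N\ge2C$ we conclude that $\delta(G)\le2C$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Assertion (ii) follows from (i) for the space $\ell_p(X)$. Indeed, let $G$ act on $\ell_p(G;X)$ by right translations, take $\xi=f$ in \eqref{gamma}, and average the $p$-th powers over $g$.

To prove (i), call a family of pairs $(G,S)$ \emph{uniform} if $|S|$ is bounded and $\gamma_X(G,S)$ is bounded for each $X$ of nontrivial type. We need a standard fact about overlapping alternating groups.

\begin{lem}\label{glue}
If $|A\cap A'|\ge\max(3,|A'\setminus A|)$, then
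$$\Alt(A\cup A')=\Alt(A)\,\Alt(A')\,\Alt(A).$$
\end{lem}

\begin{proof}
Let $g\in\Alt(A\cup A')$ and $B=A'\setminus A$. Some $h\in\Alt(A)$ maps $gB\cap A$ into $A\cap A'$, so that $hgB\subset A'$. Since $|A'\setminus B|\ge2$, there is $h'\in\Alt(A')$ such that $h'hg$ fixes $B$ pointwise. Then $h'hg\in\Alt(A)$.
\end{proof}

\begin{lem}\label{alt}
The groups $\Alt(N)$, $N\ge2^{90}$, form a uniform family with suitable generating sets consisting of involutions.
\end{lem}

\begin{proof}
First let $N$ and $S=S_N$ be as in Theorem~\ref{special}. Fix a transposition $\tau$, and let $S'$ be the set of even elements of the form $xsy^{-1}$ with $s\in S$ and $x,y\in\{1,\tau\}$. It generates $\Alt(N)$ by Schreier's lemma. Given a representation of $\Alt(N)$ on $Y\subset X$, consider the functions $F:\Sym(N)\to Y$ such that $F(hx)=hF(x)$ for all even $h$. With the norm $(\|F(1)\|^2+\|F(\tau)\|^2)^{1/2}$, right translation on these functions is a representation of $\Sym(N)$ in $X\oplus_2X$.

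Take $F(1)=F(\tau)=\xi$. For $x\in\{1,\tau\}$ and $s\in S$ we have $F(xs)-F(x)=s'\xi-\xi$ for some $s'\in S'$. For even $g$ we have $F(g)-F(1)=g\xi-\xi$. Hence
$$\gamma_X(\Alt(N),S')\le\sqrt2\,\gamma_{X\oplus_2X}(\Sym(N),S).$$

For a general $N$, choose $N_0$ of the above form with $N_0\le N<2^{30}N_0$. Cover $\{1,\dots,N\}$ by at most $2^{31}$ intervals of length $N_0$, each sharing at least half of its points with the preceding one. Take the union of the generating sets of their alternating groups. By Lemma~\ref{glue}, $\Alt(N)$ is a product of boundedly many of these subgroups, so we obtain a uniform family.

It remains to replace each generator by boundedly many even involutions of which it is the product. An even permutation equals $\sigma_1\sigma_2$, where $\sigma_1^2=\sigma_2^2=1$ and the two factors have the same parity. If both are odd, let $\tau_i$ be one of the transpositions of $\sigma_i$, and let $\tau_3$ be a transposition disjoint from $\tau_1$ and $\tau_2$. Then use
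$$\sigma_1\sigma_2=(\sigma_1\tau_1)(\tau_1\tau_3)(\tau_3\tau_2)(\tau_2\sigma_2),$$
and discard trivial factors.
\end{proof}

The reduction to two generators uses the commutator device of B.~H.~Neumann and H.~Neumann \cite{NN}.

\begin{proof}[Proof of Theorem~\ref{main} {\rm(i)}]
For finitely many $N$ any generating pair will do, so let $N$ exceed a large absolute constant. Let $d$ bound the size of the generating sets in Lemma~\ref{alt}, and let $M$ be the largest odd integer not exceeding $N$. Identify the $N$ points with $\Z/M\Z$, together with a point $\infty$ if $N$ is even. The first generator is the even permutation $a:x\mapsto x+1$, which fixes $\infty$. Put
$$L=4^{d+1},\qquad J=\lfloor M/L\rfloor-4,\qquad B=\{jL,\ jL+1:\ 0\le j<J\}.$$
The translates $B+i$ and $B+i'$ are disjoint when $2\le|i-i'|\le L-2$.

Let $s_1,\dots,s_d$ be the generators of $\Alt(B)$ given by Lemma~\ref{alt}, with repetitions if necessary. Since $(1\,2)(3\,4)=[(1\,2),(1\,3)(2\,4)]$, we can write $s_j=[c_{2j-1},c_{2j}]$ with $c_i\in\Sym(B)$. The second generator is
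$$b=\rho\prod_{i=1}^{2d}a^{2^i}c_i\,a^{-2^i}.$$
Here $\rho$ is a product of at most two transpositions. The first exchanges $\infty$ and $(J+1)L$, and is present exactly when $N$ is even. The second exchanges $(J+2)L$ and $(J+2)L+1$. We include or omit it so that $b$ is odd if $G=\Sym(N)$ and even if $G=\Alt(N)$.

The element $b_i=a^{-2^i}b\,a^{2^i}$ is the product of $c_i$, of permutations of the sets $B+2^l-2^i$ with $l\ne i$, and of $\rho_i=a^{-2^i}\rho\,a^{2^i}$. The nonzero numbers $2^l-2^i$ are even, pairwise distinct and at most $L/4$ in modulus. So these translates of $B$ are disjoint from each other and from $B$. The supports of the $\rho_i$ avoid all these sets. It follows that
$$[b_{2j-1},b_{2j}]=s_j\,[\rho_{2j-1},\rho_{2j}].$$
The supports of $\rho_{2j-1}$ and $\rho_{2j}$ meet at most in $\infty$, so the last commutator is trivial or is a $3$-cycle disjoint from $B$. Since $s_j^2=1$, we get $s_j=[b_{2j-1},b_{2j}]^3$. Thus each $s_j$ is a word of bounded length in $a$ and $b$.

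The sets $B+i=a^iB$, $0\le i\le6L$, cover $\Z/M\Z$, and consecutive ones share half of their points. By Lemma~\ref{glue}, $\Alt(\Z/M\Z)$ is a product of boundedly many of the groups $a^i\Alt(B)a^{-i}$. If $N$ is even, apply the lemma once more with $A=\Z/M\Z$ and $A'=bA$. If $G=\Sym(N)$, use also $G=\Alt(N)\cup b\,\Alt(N)$. In all cases, every element of $G$ is a product of boundedly many elements of $\Alt(B)\cup\{a^{\pm1},b^{\pm1}\}$.

Hence $S_G=\{a,b\}$ generates $G$. If $\delta(S_G)\le1$ in a representation of $G$ in $X$, then $\delta(s_j)\les1$ for all $j$. Lemma~\ref{alt} gives $\delta(\Alt(B))\les1$, and therefore $\delta(G)\les1$.
\end{proof}

\section{Open problems}

Our generators are built separately for each $N$ and are not presented as images of the generators of one rigid group. In the Hilbert space setting, Caprace and Kassabov \cite{CK} found groups with property (T) that have infinitely many alternating quotients.

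\begin{pb}
Is there a finitely generated group with infinitely many alternating quotients, all of whose affine isometric actions on uniformly convex spaces have fixed points?
\end{pb}

The constant in Lemma~\ref{bilinear} is exponential in the index $q$ of \eqref{type}, and we have not tracked the constant in Theorem~\ref{laf}.

\begin{pb}
Can one choose the generators in Theorem~\ref{main} so that $\gamma_X(G,S_G)$ is bounded by a polynomial in $q$ and $\kappa$?
\end{pb}

Finally, \eqref{poincare} makes sense for metric targets. Averages exist in Hadamard spaces, but the differences of higher order in Lemma~\ref{smooth} rely on the linear structure.

\begin{pb}
Can the symmetric groups be made into expanders with respect to every Hadamard space?
\end{pb}

\begin{thebibliography}{99}

\bibitem{Ba} D. A. Barrington. Bounded-width polynomial-size branching programs recognize exactly those languages in $NC^1$. \emph{J. Comput. System Sci.} 38 (1989), 150--164.

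\bibitem{Be} V. E. Bene\v s. \emph{Mathematical theory of connecting networks and telephone traffic.} Academic Press, 1965.

\bibitem{BLR} M. Blum, M. Luby and R. Rubinfeld. Self-testing/correcting with applications to numerical problems. \emph{J. Comput. System Sci.} 47 (1993), 549--595.

\bibitem{CK} P.-E. Caprace and M. Kassabov. Tame automorphism groups with property (T) and alternating quotients. \emph{Trans. Amer. Math. Soc.} 376 (2023).

\bibitem{HN} T. Hyt\"onen and A. Naor. Heat flow and quantitative differentiation. \emph{J. Eur. Math. Soc.} 21 (2019), 3415--3466.

\bibitem{K} M. Kassabov. Symmetric groups and expander graphs. \emph{Invent. Math.} 170 (2007), 327--354.

\bibitem{LS} T. de Laat and M. de la Salle. Actions of higher rank groups on uniformly convex Banach spaces. arXiv:2303.01405.

\bibitem{L1} V. Lafforgue. Un renforcement de la propri\'et\'e (T). \emph{Duke Math. J.} 143 (2008), 559--602.

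\bibitem{L2} V. Lafforgue. Propri\'et\'e (T) renforc\'ee banachique et transformation de Fourier rapide. \emph{J. Topol. Anal.} 1 (2009), 191--206.

\bibitem{Li} B. Liao. Strong Banach property (T) for simple algebraic groups of higher rank. \emph{J. Topol. Anal.} 6 (2014), 75--105.

\bibitem{LR} M. Luby and C. Rackoff. How to construct pseudorandom permutations from pseudorandom functions. \emph{SIAM J. Comput.} 17 (1988), 373--386.

\bibitem{MN} M. Mendel and A. Naor. Nonlinear spectral calculus and super-expanders. \emph{Publ. Math. IH\'ES} 119 (2014), 1--95.

\bibitem{Mi} M. Mimura. Superintrinsic synthesis in fixed point properties. arXiv:1505.06728.

\bibitem{NN} B. H. Neumann and H. Neumann. Embedding theorems for groups. \emph{J. London Math. Soc.} 34 (1959), 465--479.

\bibitem{O1} I. Oppenheim. Banach property (T) for $\SL_n(\Z)$ and its applications. \emph{Invent. Math.} 234 (2023); arXiv:2207.04407.

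\bibitem{O2} I. Oppenheim. Banach fixed point property for Steinberg groups over commutative rings. arXiv:2307.11064.

\bibitem{P1} G. Pisier. Holomorphic semigroups and the geometry of Banach spaces. \emph{Ann. of Math.} 115 (1982), 375--392.

\bibitem{P2} G. Pisier. Complex interpolation between Hilbert, Banach and operator spaces. \emph{Mem. Amer. Math. Soc.} (2010), no. 978.

\bibitem{dlS} M. de la Salle. Strong property (T) for higher-rank lattices. \emph{Acta Math.} 223 (2019), 151--193.

\bibitem{X} Q. Xu. Vector-valued Littlewood-Paley-Stein theory for semigroups II. \emph{Int. Math. Res. Not.} (2020); arXiv:1803.05107.

\bibitem{Y} J. Yao. Strong Banach property (T) for $\SL_3(\mathbb R)$. arXiv:2611.30842.

\end{thebibliography}

\end{document}
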